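\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\ran}{Ran}

\begin{document}
\title{Finn's starting problem at large Reynolds number:\\
attainability of steady Navier-Stokes flows\\
past a rigid body of generic shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rigid body in a three-dimensional viscous fluid is accelerated from rest along a line and, after a finite time, keeps a constant speed $\lambda$. Finn's starting problem asks whether the flow tends to a steady solution. Galdi, Heywood and Shibata proved that it does when $\lambda$ is small. We remove the smallness of $\lambda$ for bodies of generic smooth shape, by choosing the acceleration suitably. For such a body and every $\lambda>0$ outside a countable set, which can be made to avoid any prescribed speed, the flow from rest stays smooth and converges uniformly to a physically reasonable steady solution. No stability of that solution is assumed, and no external force is used. The main step is to show that, for a generic shape, the speed of the body acts on every neutral mode of every steady flow.
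\end{abstract}

\section{Introduction and results}

Suppose that a rigid body moves with velocity $-h(t)e$, where $e=(1,0,0)$, through an incompressible fluid of unit viscosity. Seen from the body, the fluid occupies a fixed exterior domain $\Omega\subset\R^3$ with $C^\infty$ boundary, and its velocity and pressure satisfy
\begin{equation}\label{NS}
\begin{split}
&\partial_tu+u\cdot\nabla u=\Delta u-\nabla p-h\,\partial_1u,\qquad \dv u=0,\\
&u|_{\partial\Omega}=-he,\qquad u\to0\quad\mbox{as }|x|\to\infty .
\end{split}
\end{equation}
A constant speed $\lambda>0$, which plays the role of the Reynolds number, leads to the steady problem
\begin{equation}\label{NSs}
\begin{split}
&U\cdot\nabla U=\Delta U-\nabla p-\lambda\,\partial_1U,\qquad \dv U=0,\\
&U|_{\partial\Omega}=-\lambda e,\qquad U\to0\quad\mbox{as }|x|\to\infty .
\end{split}
\end{equation}
By a steady solution we mean a solution of \eqref{NSs} with $\nabla U\in L^2(\Omega)$. One exists for every $\lambda$ by Leray \cite{L}, and each of them is physically reasonable in Finn's sense by Babenko \cite{Ba}, see also \cite{Ga}. Finn \cite{F} asked whether such flows can be produced from rest: if $u(0)=0$, $h(0)=0$ and $h(t)=\lambda$ for $t\ge T_0$, does $u(t)$ tend to a steady solution?

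After partial results of Heywood \cite{He1}, Galdi, Heywood and Shibata \cite{GHS} gave an affirmative answer for small $\lambda$. Hishida and Maremonti \cite{HM} allowed large initial motions in $L^3$, and Palma \cite{P} treated those in $L^p$, $2<p<3$. Takahashi \cite{T} improved the rate and covered higher dimensions, and Galdi and Hishida \cite{GH} studied the transition between two translations. All these papers assume that the terminal speed is small. The steady solution is then unique and stable.

For large $\lambda$ there are three new difficulties. The steady solutions are not known to form a branch, they are expected to be unstable, and the unsteady solution is not known to remain smooth. One therefore cannot expect convergence for every $h$, and the question is whether \emph{some} acceleration of the body produces a steady flow. We show that this is so for a generic shape.

Fix a smooth exterior domain $\Omega_0$ and a ball $B_R$ containing $\R^3\setminus\Omega_0$. Let $\mathcal D$ be the set of $C^\infty$ diffeomorphisms of $\R^3$ which equal the identity outside $B_R$, with the $C^\infty$ topology. It is a Baire space, so its residual subsets (complements of meagre sets) are dense. Our main result is the following.

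\begin{theorem}\label{starting}
Let $Z\subset(0,\infty)$ be any countable set. There is a residual set $\mathcal G\subset\mathcal D$ with the following property. For each $\Omega=\Phi(\Omega_0)$ with $\Phi\in\mathcal G$ there is a countable set $N$, disjoint from $Z$, such that for every $\lambda\in(0,\infty)\setminus N$ and every $\varepsilon>0$ one can find a steady solution $U$ of \eqref{NSs}, a time $T_0$ and $h\in C^\infty([0,\infty))$ with
\begin{equation}\label{h}
h=0\ \mbox{ near }t=0,\qquad h=\lambda\ \mbox{ on }[T_0,\infty),\qquad 0\le h\le\lambda+\varepsilon,
\end{equation}
for which the strong solution of \eqref{NS} with $u(0)=0$ exists and is smooth for all time, and
\begin{equation}\label{attain}
\|u(t)-U\|_{L^\infty(\Omega)}=O(t^{-1/2})\qquad\mbox{as }t\to\infty .
\end{equation}
\end{theorem}

Thus, for any body and any Reynolds number, the starting problem becomes solvable after a change of shape that is arbitrarily small in $C^\infty$. The scalar function $h$ is the only quantity we choose, however many unstable modes $U$ has. The theorem does not decide the case of a particular shape such as the ball, nor the speeds in $N$. Large initial motions, in the spirit of \cite{HM}, can also be admitted.

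\begin{corollary}\label{large}
Let $\Omega$, $\lambda$, $\varepsilon$ be as in Theorem \ref{starting}. For every $u_0\in L^2_\sigma(\Omega)$ there are a smooth $h$ satisfying \eqref{h} and a weak solution of \eqref{NS} with $u(0)=u_0$ which is smooth for large $t$ and satisfies \eqref{attain}.
\end{corollary}

The proof rests on a description of all steady solutions. Fix a smooth solenoidal field $b$ with $b=0$ in $B_R$ and $b=e$ outside $B_{2R}$. Put
\[
B(v,\psi)=v\cdot\nabla\psi+\psi\cdot\nabla v,\qquad
B^\dagger(v,\varphi)=-v\cdot\nabla\varphi+(\nabla v)^{\top}\varphi,
\]
where $((\nabla v)^\top\varphi)_i=\partial_iv\cdot\varphi$. For the relative velocity $v=U+\lambda e$ and $\omega\in\R$ we set
\[
L_v=-\Delta+B(v,\cdot),\qquad L_v^\dagger=-\Delta+B^\dagger(v,\cdot),\qquad
g_\omega=i\omega(b-e)+L_vb .
\]
The term $g_\omega$ is what an oscillation of the speed with frequency $\omega$ contributes to the linearized equation. A \emph{neutral mode} of $U$ is a nonzero solution of
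\[
(i\omega+L_v^\dagger)\varphi+\nabla p=0,\qquad \dv\varphi=0,\qquad \varphi|_{\partial\Omega}=0,
\]
with $\omega\in\R$, in the space $X_\omega$ of decaying fields defined in Section 2.

\begin{theorem}\label{generic}
Let $Z\subset(0,\infty)$ be countable. There is a residual set $\mathcal G\subset\mathcal D$ such that the following holds in $\Omega=\Phi(\Omega_0)$ for $\Phi\in\mathcal G$.
\begin{enumerate}
\item The steady solutions $(\lambda,U)$, $\lambda>0$, form a one-dimensional real analytic manifold $\Sigma$. One component $\Sigma_0$ is an open arc, with $\lambda\to0$ at one end and $\lambda\to\infty$ at the other.
\item Every neutral mode of every steady solution satisfies $\int_\Omega g_\omega\cdot\varphi\,dx\ne0$.
\item The set $N$ of speeds at which some steady solution has a neutral mode is countable and disjoint from $Z$.
\end{enumerate}
\end{theorem}

We shall see that every point of $\Sigma_0$ without neutral modes is attainable from rest. The flow is led slowly along $\Sigma_0$, and a small correction of the speed keeps it there. This is the quasi-static deformation method of Coron and Tr\'elat \cite{CT}, applied to Couette flows in \cite{ScT}. Steering a flow onto a stable manifold is an idea of Fursikov \cite{Fu}, and the second assertion above is Fattorini's criterion \cite{Fa}, restricted to the imaginary axis. In an exterior domain the essential spectrum reaches the origin, so there is no spectral gap to work with. We instead treat $U$ as a compact perturbation of the Oseen problem, as in the stability theory of Sazonov \cite{Sa}, and combine the decay estimates of Hishida \cite{Hi} with an operator version of Wiener's lemma \cite{BP}.

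The generic structure of steady solutions has been studied with forces or boundary values as parameters, see \cite{FT}, \cite{Ga07}. Neither is available in Finn's problem. Transversality with respect to the domain was developed by Saut and Temam \cite{ST} and by Henry \cite{Hen}, from whom we take the use of rapidly oscillating deformations. Repeated shape derivatives and Dirichlet-to-Neumann operators were used for the Stokes eigenvalues by Chitour, Kateb and Long \cite{CKL}. In our problem, failure of transversality gives one quadratic identity between the wall shears of several fields with different time frequencies. The new point is that a certain entry of a symbol of order $-1$ sees only these frequencies, and so separates the fields.

Section 2 contains preliminaries. In Section 3 we study variations of the shape, and in Section 4 we deduce Theorem \ref{generic}. Section 5 solves the linearized problem along $\Sigma_0$. Theorem \ref{starting} and Corollary \ref{large} are proved in Section 6.

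\section{Preliminaries}

We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$ and $\langle f,g\rangle=\int_\Omega f\cdot g\,dx$. This pairing is bilinear also for complex fields, and spaces are complexified where needed. Let $\PP:L^q\to L^q_\sigma$ be the Helmholtz projection, and let $A_\lambda=-\PP(\Delta-\lambda\partial_1)$ be the Oseen operator with domain $D_q=W^{2,q}\cap W^{1,q}_0\cap L^q_\sigma$. Define
\begin{gather*}
Y=L^{12/11}\cap L^4,\qquad Y_\sigma=\PP Y,\\
X=X_0=\{w\in D_4\cap L^{12/5};\ \nabla w\in L^{3/2},\ \partial_1w,\nabla^2w\in L^{12/11}\},\\
X_\omega=D_{12/11}\cap D_4\subset X\qquad(\omega\ne0),
\end{gather*}
with their natural norms. Then
\begin{equation}\label{iso}
i\omega+A_\lambda:X_\omega\to Y_\sigma\quad\mbox{is an isomorphism for real $\omega$ and real $\lambda\neq0$.}
\end{equation}
For $\omega\ne0$ this holds because $-i\omega$ lies in the resolvent set of $A_\lambda$ in every $L^q_\sigma$, $1<q<\infty$, see \cite{KS}. For $\omega=0$ we use \cite[Theorem VII.7.1]{Ga}: if $f\in L^q$ and $1<q<2$, the steady Oseen problem has a unique solution with $\nabla^2w,\partial_1w,\nabla p\in L^q$, $\nabla w\in L^{4q/(4-q)}$ and $w\in L^{2q/(2-q)}$. When $q=12/11$ the Sobolev inequality gives $w\in L^4$, and $L^4$ regularity for $(1+A_\lambda)w=w+\PP f$ gives $w\in D_4$.

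Since $X\subset W^{1,\infty}$, the H\"older and Sobolev inequalities yield
\begin{equation}\label{prod}
\big\||\psi|\,|\nabla w|\big\|_Y\le C\|\psi\|_X\|w\|_X,\qquad
\|w\cdot\nabla w\|_Y\le C\|\nabla w\|_2\|w\|_X .
\end{equation}

Every steady solution satisfies $U\in L^q$ for $2<q\le\infty$ and $\nabla U\in L^r$ for $4/3<r\le\infty$, see \cite[Section X.6]{Ga}. Hence $U\cdot\nabla U\in Y$. By \eqref{iso} and uniqueness for the Oseen problem, $v=U+\lambda e$ has the form $\lambda b+w$ with $w\in X$. We therefore identify the set of steady solutions with
\[
\Sigma=\{(\lambda,w)\in(0,\infty)\times X;\ \PP(-\Delta v+v\cdot\nabla v)=0,\ v=\lambda b+w\}.
\]
Note that $g_\omega\in Y$, because $\partial_1w\in Y$. For small $\lambda$ there is a steady solution with
\begin{equation}\label{small}
[U]:=\|U\|_{12/5}+\|U\|_\infty\le C\lambda^{1/2},
\end{equation}
see \cite{Sh} and \cite[(3.1)]{HM}. It is the only one, since its difference $d\in X$ from any other satisfies $\|\nabla d\|_2^2\le C\|U\|_3\|\nabla d\|_2^2$.

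\begin{lemma}\label{fred}
Let $v=\lambda b+w$ with $\lambda>0$ and $w\in X$, and let $\omega\in\R$. The operators
\[
\cL_\omega=\PP(i\omega+L_v),\qquad \cL_\omega^\dagger=\PP(i\omega+L_v^\dagger)
\]
are Fredholm of index zero from $X_\omega$ to $Y_\sigma$. If $\ell\in Y_\sigma^*$ and $f\in Y$ satisfy $\ell(\cL_\omega\psi)=\langle f,\psi\rangle$ for all $\psi\in X_\omega$, then $\ell=\langle\varphi,\cdot\rangle$ for some $\varphi\in X_\omega$ with $\cL^\dagger_\omega\varphi=\PP f$. The same holds with the two operators interchanged.
\end{lemma}

\begin{proof}
The operators differ from $i\omega+A_{\pm\lambda}$ by $\PP B(U,\cdot)$ and $\PP B^\dagger(U,\cdot)$, where $U=v-\lambda e$. These are compact, by the Rellich theorem on a large ball and the H\"older inequality outside it. This proves the first statement.

We have $\langle\cL_\omega\psi,\varphi\rangle=\langle\psi,\cL^\dagger_\omega\varphi\rangle$. Indeed, a cut-off at radius $\rho$ produces errors $O(\rho^{-1/2})$, as $X\subset L^{12/5}$. So the kernel of each operator embeds in the annihilator of the range of the other. Both indices vanish, hence both embeddings are onto. Now $f$ annihilates $\ker\cL_\omega$, so $\PP f=\cL_\omega^\dagger\varphi_1$ for some $\varphi_1$. The functional $\ell-\langle\varphi_1,\cdot\rangle$ annihilates $\ran\cL_\omega$, and is thus given by an element of $\ker\cL^\dagger_\omega$.
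\end{proof}

In particular, $U$ has no neutral mode if and only if every $\cL_\omega$ is invertible, and the second assertion of Theorem \ref{generic} means that
\begin{equation}\label{onto}
X_\omega\times\C\ni(\psi,c)\mapsto\cL_\omega\psi+c\,\PP g_\omega\in Y_\sigma
\quad\mbox{is onto for every $\omega\in\R$.}
\end{equation}

\begin{lemma}\label{proper}
The map $\Sigma\ni(\lambda,w)\mapsto\lambda\in(0,\infty)$ is proper.
\end{lemma}

\begin{proof}
Let $(\lambda_j,w_j)\in\Sigma$ and $\lambda_j\to\lambda>0$. Leray's a priori estimate \cite[Section X.4]{Ga} bounds $\|\nabla w_j\|_2$. Along a subsequence, $\nabla w_j\to\nabla w$ weakly in $L^2$ and $w_j\to w$ in $L^4$ on bounded sets. The limit gives a steady solution, so $(\lambda,w)\in\Sigma$. Every point of $\Sigma$ satisfies
\[
\|\nabla w\|_2^2=-\lambda\langle\nabla b,\nabla w\rangle-\lambda\langle v\cdot\nabla b,w\rangle .
\]
Since $\nabla b$ has compact support, it follows that $d_j=w_j-w$ satisfies $\|\nabla d_j\|_2\to0$. Subtracting the equations and using \eqref{prod}, we get
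\[
\|\cL_0d_j\|_Y\le C|\lambda_j-\lambda|(1+\|d_j\|_X)+C\|\nabla d_j\|_2\|d_j\|_X .
\]
Lemma \ref{fred} gives $\|d\|_X\le C(\|\cL_0d\|_Y+\|\nabla d\|_2)$ for $d\in X$. Hence $d_j\to0$ in $X$.
\end{proof}

We finally recall the estimates for the unsteady problem. Let $h_0\in C^1([0,\infty))$ with $|h_0|+|h_0'|\le m$, and let $T(t,\tau)$ be the evolution operator of $\partial_tw+A_{h_0(t)}w=0$. By Hishida \cite[Proposition 2.2, Theorem 2.1]{Hi}, for all $t>\tau\ge0$,
\begin{align}
\|T(t,\tau)\PP f\|_r&\le C(t-\tau)^{-\frac32(\frac1q-\frac1r)}\|f\|_q
&&(1<q\le r\le\infty),\label{d1}\\
\|T(t,\tau)\PP\dv F\|_r&\le C(t-\tau)^{-\frac12-\frac32(\frac1q-\frac1r)}\|F\|_q
&&(\tfrac32\le q\le r\le\infty),\label{d2}
\end{align}
where $q<\infty$ and $C=C(m,q,r,\Omega)$. The operator in \eqref{d2} is defined by duality from $\nabla T(t,\tau)^*$, and its case $r=\infty$ follows by composition with \eqref{d1}. For constant $h_0$ see \cite{KS}.

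Put $\gamma(t)=\min\{t^{-1/2},t^{-9/8}\}$ and read $B(U,w)$ as $\dv(U\otimes w+w\otimes U)$. Taking $q=24$ and $24/11$ in \eqref{d2}, and $q=4$ and $12/11$ in \eqref{d1}, we obtain
\begin{equation}\label{ker}
\begin{split}
\|T(t,\tau)\PP B(U,w)\|_{24}&\le C\gamma(t-\tau)[U]\|w\|_{24},\\
\|T(t,\tau)\PP f\|_{24}&\le C\gamma(t-\tau)\|f\|_Y .
\end{split}
\end{equation}
The identity
\[
T(t,\tau)-e^{-(t-\tau)A_\lambda}=\int_\tau^t(\lambda-h_0(\sigma))\,T(t,\sigma)\PP\,\partial_1e^{-(\sigma-\tau)A_\lambda}\,d\sigma
\]
then gives, for $|\lambda|\le m$,
\begin{equation}\label{freeze}
\big\|\big(T(t,\tau)-e^{-(t-\tau)A_\lambda}\big)\PP\big(B(U,w)+f\big)\big\|_{24}
\le C\sup_{[\tau,t]}|h_0-\lambda|\,\big([U]\|w\|_{24}+\|f\|_Y\big).
\end{equation}

\section{Variation of the shape}

Our first lemma is a variant of Henry's transversality theorem \cite{Hen}. It says that at a generic parameter every solution of a system, even an overdetermined one, can be continued to first order in every direction.

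\begin{lemma}\label{lift}
Let $\mathcal X,\mathcal Y$ be separable Banach spaces, and let $\mathcal P$ be a separable Fr\'echet space continuously embedded in a Banach space $\mathcal P_0$. Let $F$ be a $C^\infty$ map from an open subset of $\mathcal X\times\mathcal P_0$ to $\mathcal Y$. Assume that at each zero of $F$ the derivative $D_xF$ has finite-dimensional kernel and closed complemented range. Then, for $p$ outside a meagre subset of $\mathcal P$,
\[
F(x,p)=0\quad\Longrightarrow\quad D_pF(x,p)\mathcal P\subset\ran D_xF(x,p).
\]
\end{lemma}

\begin{proof}
By the Lyapunov-Schmidt reduction, the zeros of $F$ near a given one are the points $(x(y,p),p)$ with $f(y,p):=F(x(y,p),p)=0$, where $y\in\R^n$ and $x(y,p)$ is smooth. Countably many such charts cover the zeros in $\mathcal X\times\mathcal P$. By the chain rule it suffices to prove the assertion for $f$.

Suppose that $f(y,p)=0$ and $D_pf\,\xi\notin\ran D_yf$. We may take $\xi$ from a fixed countable dense subset of $\mathcal P$. Let $r$ be the rank of $D_yf$. From a fixed countable separating subset of $\mathcal Y^*$ choose $\ell=(\ell_0,\dots,\ell_r)$ injective on $\ran D_yf+\R D_pf\,\xi$, and put $g=\ell\circ f$. At $(y,p)$ the map $(D_yg,D_pg\,\xi)$ is onto $\R^{r+1}$, but $D_yg$ is not.

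There are countably many pairs $(\ell,\xi)$. For each, cover the open set where $(D_yg,D_pg\,\xi)$ is onto by countably many products $K\times O$ contained in it, with $K$ a compact ball and $O\subset\mathcal P$ open. The set
\[
\{p\in O;\ \mbox{for some $y\in K$, $g(y,p)=0$ and $D_yg(y,p)$ is not onto}\}
\]
is closed in $O$. By the finite-dimensional parametric transversality theorem it meets each line $p+\R\xi$ in a null set, so it is nowhere dense. Every exceptional $p$ lies in one of these sets.
\end{proof}

We apply the lemma to systems built from the following equations in $\Omega=\Phi(\Omega_0)$:
\begin{align}
&-\Delta v+v\cdot\nabla v+\nabla p_v=0,&& v=\lambda b+w,\quad\lambda>0,\ w\in X,\label{e1}\\
&(i\omega+L_v^\dagger)\varphi+\nabla p_\varphi=0,&&\omega\in\R\setminus\{0\},\ \varphi\in X_\omega,\label{e2}\\
&\langle g_\omega,\varphi\rangle=0,\label{e3}\\
&(i\omega+L_v)\psi_0+cg_\omega+\nabla p_\psi=0,&&c\in\C,\ \psi_0\in X_\omega,\label{e4}\\
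&L_v^\dagger z+\re B^\dagger(\psi,\varphi)+\nabla p_z=0,&&\psi=\psi_0+cb,\quad z\in X.\label{e5}
\end{align}
The fields $w,z$ are real and $\varphi,\psi_0$ are complex. The numbers $\lambda,\omega,c$ and the pressure gradients, which lie in $Y$, count among the unknowns. Equation \eqref{e4} implies that $(i\omega+L_v)\psi$ is a gradient.

Let (S) denote the system \eqref{e1}, \eqref{e2}, \eqref{e4}, \eqref{e5}. Its solutions are smooth up to the boundary. We list their fields and frequencies as
\[
(W^1,\dots,W^6)=(v,z,\varphi,\psi,\bar\varphi,\bar\psi),\qquad
(\mu_1,\dots,\mu_6)=(0,0,i\omega,i\omega,-i\omega,-i\omega).
\]
Let $n$ be the unit normal pointing into the fluid. The wall shears $S^\alpha=\partial_nW^\alpha|_{\partial\Omega}$ are tangential, because $W^\alpha$ is solenoidal and vanishes on $\partial\Omega$. Set
\[
Q_1=\sym\big(\partial_nv\otimes\partial_nz+\re(\partial_n\psi\otimes\partial_n\varphi)\big),\qquad
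Q_2=\sym\im(\partial_n\psi\otimes\partial_n\varphi).
\]
Both have the form $Q=\sum J_{\alpha\beta}S^\alpha\otimes S^\beta$ with a constant symmetric matrix $J$. We consider the following countable family of systems:
\begin{itemize}
\item[(a)] the three systems \eqref{e1}, \eqref{e1}--\eqref{e2} and \eqref{e1}--\eqref{e3}, with $\lambda$ either unknown or frozen at a value in $Z$;
\item[(b)] the system (S) together with one of the constraints
\[
\tr Q_1=0,\qquad Q_1=0,\qquad Q_2=0\quad\mbox{on }\partial\Omega,\qquad\mbox{or}\quad S^\alpha=0\ \mbox{ on }\Phi(\Gamma),
\]
where $\Gamma$ runs through a countable family of closed discs whose interiors form a base of $\partial\Omega_0$.
\end{itemize}

Pull these systems back to $\Omega_0$, using the Piola transform $W\circ\Phi=(\det\nabla\Phi)^{-1}(\nabla\Phi)\widetilde W$ for the fields and composition with $\Phi$ for the pressures, equations and constraints. This does not affect $b$. We get maps $F$ that are $C^\infty$ in the unknowns and in $\Phi\in C^3$. The differential equations take values in $Y$, and the constraints in spaces of continuous functions. The linearization of the differential equations is triangular in the fields, hence Fredholm by Lemma \ref{fred}. Adding a constraint leaves the kernel finite-dimensional and the range closed and complemented.

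So Lemma \ref{lift} applies with $p=\Phi-\mathrm{id}$. \emph{We define $\mathcal G$ as the residual set on which its conclusion holds for all the systems} (a) \emph{and} (b). From now on $\Omega=\Phi(\Omega_0)$ with $\Phi\in\mathcal G$.

Let us spell out the derivative in $\Phi$. Given a real $\theta\in C^\infty(\partial\Omega)$, take $\xi\in C_0^\infty(B_R)$ with $\xi=\theta n$ on $\partial\Omega$, and move $\Omega$ by $\mathrm{id}+\epsilon\xi$. If the pulled-back unknowns are kept fixed, the derivatives at $\epsilon=0$ of a field $W$ and of its pressure are
\begin{equation}\label{had}
W^\xi=\curl(\xi\times W),\qquad p^\xi=-\xi\cdot\nabla p,\qquad\mbox{with}\quad W^\xi|_{\partial\Omega}=-\theta\,\partial_nW .
\end{equation}
At a solution, $D_\Phi F$ is obtained by inserting these in the linearized equations. Consequently, for a solution of a system (b) and every $\theta$, the linearization of (S) has a solution $(W'^\alpha)$, including variations of $\lambda,\omega,c$, with boundary values $-\theta S^\alpha$, such that the variations of the shears,
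\begin{equation}\label{dS}
\partial_nW'^\alpha+\theta\,\partial_n^2W^\alpha,
\end{equation}
satisfy the linearized constraint. The variation of $n$ is tangential and does not contribute to \eqref{dS}.

Near the boundary, and with $\lambda,\omega,c$ fixed, the linearization of (S) reads
\begin{equation}\label{lin}
(\mu_\alpha-\Delta)W'^\alpha+(\mathcal RW')^\alpha+\nabla p'^\alpha=0,\qquad\dv W'^\alpha=0 .
\end{equation}
Here $\mathcal RW'$ is a linear combination of terms $W^\beta\cdot\nabla W'^\kappa$, $W'^\kappa\cdot\nabla W^\beta$ and $(\nabla W^\beta)^\top W'^\kappa$. The terms $(\nabla W'^\kappa)^\top W^\beta$ reduce to the last kind after $W'^\kappa\cdot W^\beta$ is put into the pressure. We regard \eqref{lin} as a complex linear system for six independent fields.

In a thin collar of $\partial\Omega$, the Dirichlet problem for \eqref{lin} is coercive by the Poincar\'e inequality. Solve it with tangential data $f=(f^\alpha)$ on $\partial\Omega$ and zero data on the other side, and put
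\[
\Lambda f=-(\partial_nW')_{\rm tan}.
\]
Let $\Lambda_0$ be the same operator for the Stokes system, acting on each $f^\alpha$ separately. We use the standard theory of elliptic boundary problems with smooth coefficients \cite{BdM}, \cite{Gr}. The solution is given by a Poisson operator, which is smoothing away from $\partial\Omega$. The operators $\Lambda$ and $\Lambda_0$ are classical pseudodifferential operators, and their symbols are found recursively from ordinary differential equations in the distance $y$ to $\partial\Omega$. In this recursion a derivative has order $1$ and a factor $y$ has order $-1$.

\begin{lemma}\label{symbol}
The operator $\Lambda_0$ has order $1$ and principal symbol
\[
M(k)=|k|I+\frac{k\otimes k}{|k|}.
\]
The operator $\Lambda-\Lambda_0$ has order $-1$. Its principal symbol is the sum of $\operatorname{diag}(\mu_\alpha)/(2|k|)$ and a function that is odd in $k$.
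\end{lemma}

\begin{proof}
Consider $(\mu-\Delta)W+\nabla p=0$, $\dv W=0$ in the half-space $y>0$, with tangential data of frequency $k$, and put $\nu=(|k|^2+\mu)^{1/2}$. The tangential component orthogonal to $k$ is a multiple of $e^{-\nu y}$. The remaining components have a stream function proportional to $e^{-|k|y}-e^{-\nu y}$. Thus $-\partial_y$ acts at $y=0$ by the factor $\nu$ in the direction orthogonal to $k$, and by $\nu+|k|$ in the direction of $k$. The resulting matrix is
\[
\nu I+\frac{k\otimes k}{|k|}=M(k)+\frac{\mu}{2|k|}I+O(|k|^{-3}).
\]

Since $W^\beta=yS^\beta+O(y^2)$, the terms $\mu_\alpha$ and $\mathcal R$ in \eqref{lin} have order $0$, two less than $\Delta$. They therefore enter $\Lambda$ first at order $-1$. At that order they enter linearly, and are computed in the half-space with $W^\beta$ replaced by $yS^\beta$ and $S^\beta$ frozen. The contribution of $\mu_\alpha$ was found above. The contribution $r(k,S)$ of $\mathcal R$ is linear in $S=(S^\beta)$. Rotation by $\pi$ about the normal reverses all tangent vectors, so $r(-k,-S)=r(k,S)$. Hence $r$ is odd in $k$.
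\end{proof}

Define pseudodifferential operators acting on scalar functions on $\partial\Omega$ by
\[
P^\alpha\theta=\big(\Lambda(\theta S)\big)^\alpha+\theta\,(\partial_n^2W^\alpha)_{\rm tan}.
\]

\begin{lemma}\label{vanish}
Take a solution of {\rm(S)} satisfying one of the constraints in {\rm(b)}. Then the corresponding operator $P$ below has vanishing complete symbol:
\begin{enumerate}
\item if $\tr Q_1=0$, then $P\theta=\sum J_{\alpha\beta}S^\alpha\cdot P^\beta\theta$;
\item if $Q_1=0$ or $Q_2=0$, then $P\theta=\sum J_{\alpha\beta}(\mathbf t\cdot S^\alpha)(\mathbf t\cdot P^\beta\theta)$, for any smooth real tangent field $\mathbf t$;
\item if $S^\alpha=0$ on a disc, then $P=P^\alpha$ over the interior of that disc.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W'$ be as in \eqref{dS}. Take the solution of \eqref{lin} in the collar with data $-\theta S$, cut it off in the middle of the collar, and restore the solenoidal condition there with the Bogovskii operator. This is possible because the data are tangential. The resulting fields $W''$ solve the linearization of (S) up to an error which is $O(\|\theta\|_{H^{-j}})$ in $Y$ for every $j$.

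The difference $W'-W''$ vanishes on $\partial\Omega$, so it belongs to the space on which the linearization is Fredholm. It therefore lies within $C_j\|\theta\|_{H^{-j}}$ of the finite-dimensional kernel. The tangential part of \eqref{dS} equals $P^\alpha\theta+\partial_n(W'^\alpha-W''^\alpha)$. Hence the linearized constraint shows that $P\theta$ lies within $C_j\|\theta\|_{H^{-j}}$ of a fixed finite-dimensional space, in the $L^2$ norm on $\partial\Omega$ or on the disc. By linearity this extends to complex $\theta$.

Suppose that in some chart the symbol has a leading nonzero term $p_d(x,k)$, of degree $d$. Take $\theta_\rho=\zeta(x)e^{i\rho k\cdot x}$, where the cut-off $\zeta$ satisfies $\zeta p_d(\cdot,k)\not\equiv0$. As $\rho\to\infty$, the functions $\rho^{-d}P\theta_\rho=p_d(\cdot,k)\theta_\rho+o(1)$ tend to zero weakly but not strongly in $L^2$. Their distance from a finite-dimensional space tends to zero, which is a contradiction.
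\end{proof}

\begin{proposition}\label{trivial}
If a solution of {\rm(S)} satisfies $\tr Q_1=0$ on $\partial\Omega$, then $z=0$, and either $\varphi=0$ or $\psi=0$.
\end{proposition}

\begin{proof}
\emph{Step 1.} The first operator of Lemma \ref{vanish} has principal symbol $|k|\tr Q_1+k\cdot Q_1k/|k|$. Hence $Q_1=0$.

\emph{Step 2.} Let $Q=\sum J_{\alpha\beta}S^\alpha\otimes S^\beta$ be $Q_1$ or $Q_2$. We claim that $Q=0$ on $\partial\Omega$ implies
\begin{equation}\label{sep}
\sum J_{\alpha\beta}\,\mu_\beta\,(\mathbf t\cdot S^\alpha)(\mathbf t\cdot S^\beta)=0\qquad\mbox{for all real tangent vectors $\mathbf t$.}
\end{equation}
Fix $x_0\in\partial\Omega$, an orthonormal tangent frame $\mathbf t_1=\mathbf t$, $\mathbf t_2$ near $x_0$, and coordinates whose coordinate vectors at $x_0$ are $\mathbf t_1,\mathbf t_2$. Using components in this frame, put
\[
K_{ij}(x,x')=\sum J_{\alpha\beta}S^\alpha_i(x)S^\beta_j(x').
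\]
Then $K_{ij}(x,x)=0$ and $K_{ij}(x,x')=K_{ji}(x',x)$. So on the diagonal the first derivatives $\partial'_lK_{ij}$ with respect to $x'$ are antisymmetric in $i,j$.

Let $\sigma_{ij}(x,k)$ be the complete symbol of $\Lambda_0$. The contribution of $\Lambda_0$ to the symbol at $x_0$ of the second operator of Lemma \ref{vanish} is
\begin{equation}\label{comp}
\sum_{j=1}^2\sum_{\iota\in\mathbb N_0^2}\frac{(-i)^{|\iota|}}{\iota!}\,\partial_k^\iota\sigma_{1j}(x_0,k)\,\partial_{x'}^\iota K_{1j}(x_0,x_0).
\end{equation}
The terms with $\iota=0$ vanish. At order $0$ the symbol of $P$ is therefore a constant plus $-i\sum_l\partial_{k_l}M_{12}(k)\,\partial'_lK_{12}$. This sum is odd in $k$, so it vanishes by itself. Now
\[
M_{11}=|k|+\frac{k_1^2}{|k|},\qquad M_{12}=\frac{k_1k_2}{|k|}.
\]
Taking $k=(1,0)$ and $k=(0,1)$ gives $\partial'_lK_{12}=0$ for $l=1,2$. Thus all terms of \eqref{comp} with $|\iota|=1$ vanish as well.

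By Lemma \ref{symbol}, the even part of the symbol of order $-1$ is now
\[
-\frac12\sum_{j,l,l'}\partial_{k_l}\partial_{k_{l'}}M_{1j}(k)\,\partial'_l\partial'_{l'}K_{1j}
+\frac1{2|k|}\sum J_{\alpha\beta}\,\mu_\beta S_1^\alpha S_1^\beta ,
\]
and it must be zero. All second derivatives of $M_{11}$ and $M_{12}$ vanish at $k=(1,0)$. For those containing $\partial_{k_1}$ this follows from homogeneity of degree one. For $\partial_{k_2}^2$ it follows from
\[
M_{11}(1,k_2)=2+O(k_2^4),\qquad M_{12}(1,k_2)=k_2+O(k_2^3).
\]
This proves \eqref{sep}.

\emph{Step 3.} For $Q_1$, identity \eqref{sep} reads $\omega\im\big((\mathbf t\cdot\partial_n\psi)(\mathbf t\cdot\partial_n\varphi)\big)=0$. As $\omega\ne0$, this means $Q_2=0$. We can then apply \eqref{sep} to $Q_2$, and find that the real part vanishes too. Returning to $Q_1=0$, we obtain
\[
(\mathbf t\cdot\partial_n\psi)(\mathbf t\cdot\partial_n\varphi)=0,\qquad
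(\mathbf t\cdot\partial_nv)(\mathbf t\cdot\partial_nz)=0
\]
for all $\mathbf t$. A product of two nonzero linear forms is nonzero. Hence, in each of the pairs $(\psi,\varphi)$ and $(v,z)$, the shear of one field vanishes on a nonempty open subset of $\partial\Omega$.

\emph{Step 4.} Suppose that $W=W^\alpha$ has zero shear on one of the discs in (b), and that $(\mu_\alpha+L_v)W$ or $(\mu_\alpha+L_v^\dagger)W$ is a gradient. We show that $W=0$.

Over the disc, the symbol of $P^\alpha$ of order $0$ is $(\partial_n^2W)_{\rm tan}$, which vanishes by Lemma \ref{vanish}. The normal component vanishes because $\partial_n\dv W=0$ and $\nabla W=0$ on the disc. So $W$, $\nabla W$ and $\nabla^2W$ are zero there. By the equation the pressure is constant on the disc, say zero.

Extend $W$ and its pressure by zero across the disc, and extend the coefficient $v$ smoothly. The extension solves the same linear system and is therefore smooth. From $\Delta W=-\curl\curl W$ and the curl of the equation, $G=(W,\curl W)$ satisfies $|\Delta G|\le C(|G|+|\nabla G|)$ locally. By Aronszajn's theorem \cite{Ar}, such a function vanishes on a connected open set once it vanishes on a ball. Thus $W=0$ in $\Omega$.

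Applied to the first pair, this gives $\psi=0$ or $\varphi=0$. Then $L_v^\dagger z$ is a gradient, and the same argument applies to the second pair; for $W=v$ we use the linear equation $-\Delta W+v\cdot\nabla W+\nabla p=0$. Since $v\to\lambda e\ne0$ at infinity, we conclude that $z=0$.
\end{proof}

\section{Steady solutions}

\begin{proposition}\label{regular}
At every solution of a system {\rm(a)}, with $\varphi\neq0$ if $\varphi$ occurs, the derivative with respect to the unknowns is onto.
\end{proposition}

\begin{proof}
Consider first \eqref{e1}--\eqref{e3}. The range of the derivative is closed. Let
\[
(f_0,f_1,f_2)\mapsto\ell_0(f_0)+\re\ell_1(f_1)+\re(cf_2)
\]
be a functional that annihilates it, with $\ell_1$ complex linear. Varying the pressures shows that $\ell_0$ and $\ell_1$ vanish on gradients. Varying $\varphi$ and using Lemma \ref{fred}, we find $\ell_1=\langle\psi_0,\cdot\rangle$, where $\psi_0$ solves \eqref{e4}. Varying $w$ then gives $\ell_0(\cL_0w')=-\re\langle B^\dagger(\psi,\varphi),w'\rangle$ for $w'\in X$. Hence $\ell_0=\langle z,\cdot\rangle$, where $z$ solves \eqref{e5}. We have obtained a solution of (S).

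Since $\Phi\in\mathcal G$, the functional also annihilates $D_\Phi F$, which we compute from \eqref{had}. The fields $v^\xi$ and $\varphi^\xi$ are solenoidal, tangential on $\partial\Omega$ and supported in $B_R$, so they are orthogonal to gradients. In $B_R$ we have $\psi_0=\psi$ and $g_\omega=-i\omega e$. Thus \eqref{e3} contributes nothing, and integration by parts gives
\begin{align*}
0&=\langle z,L_vv^\xi\rangle+\re\big\langle\psi,(i\omega+L_v^\dagger)\varphi^\xi+B^\dagger(v^\xi,\varphi)\big\rangle\\
&=\big\langle L_v^\dagger z+\re B^\dagger(\psi,\varphi),v^\xi\big\rangle
+\re\big\langle(i\omega+L_v)\psi,\varphi^\xi\big\rangle+\int_{\partial\Omega}\theta\tr Q_1
=\int_{\partial\Omega}\theta\tr Q_1 .
\end{align*}
As $\theta$ is arbitrary, $\tr Q_1=0$. Proposition \ref{trivial} gives $z=0$ and $\psi=0$. Since $\psi_0$ decays and $b\to e$, we get $c=0$ and $\psi_0=0$. So the functional is zero.

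For \eqref{e1}--\eqref{e2} we repeat the argument with $c=0$. For \eqref{e1} alone we take $\varphi=\psi=0$ and $\omega=1$. No variation of $\lambda$ was used, so the frozen systems are covered too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
By Lemma \ref{fred}, the three systems in (a) have real indices $1$, $2$ and $0$ when $\lambda$ is unknown, and one less when it is frozen. By Proposition \ref{regular}, their solution sets, with $\varphi\ne0$, are manifolds of these dimensions. Any solution involving $\varphi\neq0$ lies on the two-dimensional orbit obtained by multiplying $\varphi$ by nonzero complex numbers.

The equation defining $\Sigma$ is polynomial in $(\lambda,w)$, so $\Sigma$ is a real analytic curve. By uniqueness and Lemma \ref{proper}, its part with small $\lambda$ is a continuous graph over $\lambda$. The component $\Sigma_0$ containing this graph is not compact, so it is an open arc. Lemma \ref{proper} shows that at each end $\lambda$ tends to $0$ or to $\infty$. Uniqueness for small $\lambda$ shows that it tends to $0$ at exactly one end. This is the first assertion.

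The $\lambda$-derivative of \eqref{e1} is $L_vb=g_0$, so Proposition \ref{regular} gives \eqref{onto} for $\omega=0$. The system \eqref{e1}--\eqref{e3} has no solution with $\varphi\neq0$, since a manifold of dimension zero cannot contain an orbit. This is the second assertion.

The solution manifold of \eqref{e1}--\eqref{e2} has dimension two, so each orbit is open in it. There are thus countably many orbits, and countably many speeds admit a neutral mode with $\omega\ne0$. The speeds admitting one with $\omega=0$ are the critical values of the analytic function $\lambda$ on the curve $\Sigma$, and these are countable too.

Finally, freeze $\lambda\in Z$. Then $\cL_0$ is onto, hence invertible, at each steady solution. The solution manifold of \eqref{e1}--\eqref{e2} with $\varphi\ne0$ has dimension one, so it contains no orbit and is empty. Therefore $\lambda\notin N$.
\end{proof}

\section{Linearized problem}

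Fix a point $(\lambda_1,U_1)\in\Sigma_0$ without neutral modes. Parametrize the part of $\Sigma_0$ between the end $\lambda\to0$ and this point smoothly by $s\in(0,1]$. We write its points as $(\lambda_s,U_s)$, with $v_s=U_s+\lambda_se$, and put $(\lambda_0,U_0)=(0,0)$. By \eqref{small}, $s\mapsto U_s$ is continuous on $[0,1]$ in the norm $[\,\cdot\,]$.

Let $E=L^{24}_\sigma(\Omega)$, and let $\mathcal B(E)$ be the space of bounded operators on $E$. For $t>0$ set
\[
k_s(t)=e^{-tA_{\lambda_s}}\PP B(U_s,\cdot),\qquad
l^0_s(t)=e^{-tA_{\lambda_s}}\PP L_{v_s}b,\qquad
l^1_s(t)=e^{-tA_{\lambda_s}}\PP(b-e),
\]
and extend these by zero to $t\le0$. They are norm continuous for $t>0$, as the semigroup is analytic. By \eqref{ker}, \eqref{freeze} and dominated convergence, $k_s\in L^1(\R;\mathcal B(E))$ depends continuously on $s\in[0,1]$, and $l^0_s,l^1_s\in L^1(\R;E)$ depend continuously on $s\in(0,1]$. Below, $*$ denotes convolution in time and $\hat f(\omega)=\int e^{-i\omega t}f(t)\,dt$.

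We first construct an approximate right inverse of the operator
\[
(w,\eta)\mapsto w+k_s*w+l_s^0*\eta+l^1_s*\eta',
\]
where $\eta$ will be the correction of the speed.

\begin{lemma}\label{wiener}
There are kernels $q_s\in C_0^\infty(\R;\mathcal B(E))$ and $r_s\in C_0^\infty(\R;E^*)$, $0\le s\le1$, such that
\[
d_s:=q_s+k_s+k_s*q_s+l_s^0*r_s+l_s^1*r_s'
\quad\mbox{satisfies}\quad\|d_s\|_{L^1(\R;\mathcal B(E))}\le\tfrac14 .
\]
They are finite linear combinations of fixed kernels with coefficients smooth in $s$. Moreover, $q_s=0$ and $r_s=0$ near $s=0$, and $r_s=0$ near $s=1$.
\end{lemma}

\begin{proof}
Fix $s\in(0,1]$ and drop it from the notation. Define $\Theta(\omega):E\times\C\to E$ by
\[
\Theta(\omega)(\psi,c)=\psi+\hat k(\omega)\psi+c\,\frac{\hat l^0(\omega)+i\omega\hat l^1(\omega)}{1+i\omega}.
\]
Apart from the term $\psi$, this is the Fourier transform of an integrable kernel.

We claim that $\Theta(\omega)$ is onto. Each $k(t)$ is compact. Indeed, its adjoint is obtained by applying $\nabla e^{-tA_{-\lambda}}$, which maps into $W^{1,24/23}$, and multiplying by $U$, which tends to zero at infinity. So $\hat k(\omega)$ is compact and $\Theta(\omega)$ is Fredholm. For $f\in X_\omega$ we have $e^{-tA_\lambda}f\to0$ in $E$ as $t\to\infty$, and therefore
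\begin{equation}\label{lap}
\int_0^\infty e^{-i\omega t}e^{-tA_\lambda}(i\omega+A_\lambda)f\,dt=f .
\end{equation}
By \eqref{onto} we can solve $\cL_\omega\psi+c\,\PP g_\omega=(i\omega+A_\lambda)f$. Applying the integral operator in \eqref{lap} to both sides gives $\Theta(\omega)(\psi,(1+i\omega)c)=f$. The range is thus dense and closed, which proves the claim. When $s=1$ we can take $c=0$, so $I+\hat k(\omega)$ is itself invertible.

We now follow the proof of Wiener's lemma. Let $\zeta\in C_0^\infty(\R)$ equal one near zero. For an integrable kernel $f$, the inverse Fourier transforms of
\[
\zeta\big((\omega-\omega_0)/\delta\big)\big(\hat f(\omega)-\hat f(\omega_0)\big)
\qquad\mbox{and}\qquad
\big(1-\zeta(\delta\omega)\big)\hat f(\omega)
\]
tend to zero in $L^1$ as $\delta\to0$. Let $G_0$ be a bounded right inverse of $\Theta(\omega_0)$. For small $\delta$, the expressions
\[
G_0\Big(I+\zeta\big(\tfrac{\omega-\omega_0}\delta\big)\big(\Theta(\omega)-\Theta(\omega_0)\big)G_0\Big)^{-1},\qquad
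\Big(\big(I+(1-\zeta(\delta\omega))\hat k(\omega)\big)^{-1},\,0\Big)
\]
are right inverses of $\Theta(\omega)$ near $\omega_0$ and near infinity, respectively. By the Neumann series, each is a constant plus the transform of an integrable kernel. A finite partition of unity in $\omega$ gives a right inverse $(I+\hat q,\hat a)$ on all of $\R$, with $q$ and $a$ integrable.

Define $r\in W^{1,1}(\R;E^*)$ by $\hat r=\hat a/(1+i\omega)$. The pair $(q,r)$ has defect $d_s=0$, and we can arrange $r=0$ when $s=1$. Taking real parts and approximating in $L^1\times W^{1,1}$, we get a pair of class $C_0^\infty$ whose defect is less than $1/4$ for all parameters near $s$. Near $s=0$ the pair $(0,0)$ has this property, since $\|k_s\|_{L^1}\le C[U_s]$. The defect is affine in $(q,r)$. So we may combine finitely many pairs by a partition of unity on $[0,1]$, using only the endpoint pairs near the endpoints.
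\end{proof}

Next we let $s$ vary slowly. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,1/3]$ and $\chi=1$ on $[2/3,\infty)$. Let $s_0>0$ be so small that $q_s$ and $r_s$ vanish for $s\le s_0$, and let $T_*\ge1$. The reference motion is
\begin{equation}\label{ref}
s(t)=s_0+(1-s_0)\chi\Big(\frac t{T_*}-1\Big),\qquad
h_0(t)=\chi(t)\lambda_{s(t)},\qquad \widetilde U(t)=\chi(t)U_{s(t)},
\end{equation}
and we put $V=\widetilde U+h_0e$. We always take $T_*$ so large, depending on $s_0$, that $|h_0|+|h_0'|\le m$ with $m$ independent of $s_0$ and $T_*$. Let $T(t,\tau)$ be the evolution operator for this $h_0$, and set
\[
\mathcal M(w,\eta)(t)=w(t)+\int_0^tT(t,\tau)\PP\big[B(\widetilde U,w)+\eta L_Vb+\eta'(b-e)\big](\tau)\,d\tau .
\]
With $\varrho(t)=(1+t)^{-1/2}$, we work in the Banach space
\[
\mathcal E=\Big\{y\in C([0,\infty);E);\ \|y\|_{\mathcal E}:=\sup_{t\ge0}\|y(t)\|_{24}/\varrho(t)<\infty\Big\}.
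\]
For $y\in\mathcal E$, extended by zero to $t<0$, define $\mathcal Jy=(w,\eta)$ by
\[
w(t)=y(t)+(q_{s(t)}*y)(t),\qquad\eta(t)=(r_{s(t)}*y)(t).
\]
Then $\eta$ is smooth and supported in $[T_*,2T_*]$, and
\begin{equation}\label{J}
\|w(t)\|_{24}+|\eta(t)|+|\eta'(t)|\le C\varrho(t)\|y\|_{\mathcal E},
\end{equation}
with $C$ independent of $s_0$ and $T_*$. The operator $\mathcal J$ uses future values of $y$. This is harmless, since $h$ is chosen in advance.

\begin{proposition}\label{inverse}
If $s_0$ is small enough, and then $T_*$ is large enough, we have
\[
\|\mathcal M\mathcal Jy-y\|_{\mathcal E}\le\tfrac12\|y\|_{\mathcal E}\qquad\mbox{for all }y\in\mathcal E .
\]
\end{proposition}

\begin{proof}
Splitting the integrals at $t/2$, we find
\begin{equation}\label{tail}
\int_0^t\gamma(t-\tau)\varrho(\tau)\,d\tau\le C\varrho(t),\qquad
\int_0^{t-D}\gamma(t-\tau)\varrho(\tau)\,d\tau\le CD^{-1/8}\varrho(t),
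\end{equation}
the latter for $1\le D\le t$. Let $\|y\|_{\mathcal E}=1$. On $[0,T_*]$ we have $w=y$ and $\eta=0$. There \eqref{ker} bounds the error by $C[U_{s_0}]\varrho(t)$, which is at most $\varrho(t)/2$ for small $s_0$. Fix such an $s_0$; in the rest of the proof constants may depend on it.

Let $t\ge T_*$ and freeze $s=s(t)$. The functions $w_s=y+q_s*y$ and $\eta_s=r_s*y$ satisfy
\begin{equation}\label{frozen}
w_s+k_s*w_s+l^0_s*\eta_s+l_s^1*\eta_s'=y+d_s*y .
\end{equation}
We compare the left-hand side at time $t$ with $\mathcal M(w,\eta)(t)$, noting that $w_s(t)=w(t)$. Fix $D\ge1$ and take $T_*\ge D+1$. In both expressions the times $\tau<t-D$ contribute at most $CD^{-1/8}\varrho(t)$, by \eqref{ker}, \eqref{tail} and the compact supports of $q_s,r_s$.

For $t-D\le\tau\le t$ we have $|s(\tau)-s|\le CD/T_*$ and $|s'(\tau)|\le C/T_*$. Hence $w-w_s$, $\eta-\eta_s$ and $\eta'-\eta_s'$ are bounded there by $C_D\varrho(t)/T_*$. Likewise
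\[
|h_0(\tau)-\lambda_s|+[\widetilde U(\tau)-U_s]+\|L_{V(\tau)}b-L_{v_s}b\|_Y\le C_D/T_* .
\]
By \eqref{ker} and \eqref{freeze}, the contributions of these times to the two expressions differ by at most $C_D\varrho(t)/T_*$.

Finally, $\|d_s(\tau)\|\le C\tau^{-9/8}$ for $\tau\ge1$, uniformly in $s$. Lemma \ref{wiener} and \eqref{tail} give
\[
\|(d_s*y)(t)\|_{24}\le\tfrac14\varrho(t-D)+CD^{-1/8}\varrho(t).
\]
Altogether the error at time $t$ is at most $(\frac14+CD^{-1/8}+C_D/T_*)\varrho(t)$. We choose $D$ and then $T_*$ large.
\end{proof}

\section{Proof of the main theorem}

\begin{proposition}\label{steer}
Let $(\lambda_1,U_1)\in\Sigma_0$ have no neutral mode, and let $\varepsilon>0$. There is $\delta>0$ with the following property. If $a\in D_2$ and $\|a\|_{12/5}+\|a\|_{24}\le\delta$, then there is a smooth $h$, equal to $0$ near $t=0$ and to $\lambda_1$ for large $t$, with $0\le h\le\max_s\lambda_s+\varepsilon$, such that the strong solution of \eqref{NS} with $u(0)=a$ is global and $\|u(t)-U_1\|_\infty=O(t^{-1/2})$.
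\end{proposition}

\begin{proof}
With the reference motion \eqref{ref}, we look for
\begin{equation}\label{decomp}
h=h_0+\eta,\qquad u=\widetilde U+\eta(b-e)+w .
\end{equation}
Then $u+he=V+\eta b+w$, and \eqref{NS} becomes
\[
\partial_tw+L_V(w+\eta b)+\eta'(b-e)+(w+\eta b)\cdot\nabla(w+\eta b)+\nabla p=-f,
\]
with $\dv w=0$, $w|_{\partial\Omega}=0$, $w(0)=a$ and
\[
f=\partial_t\widetilde U+(\chi^2-\chi)\,v_{s_0}\cdot\nabla U_{s_0}.
\]
The integral form of this problem is
\begin{equation}\label{int}
\mathcal M(w,\eta)=H-\mathcal N(w,\eta),
\end{equation}
where
\begin{align*}
H(t)&=T(t,0)a-\int_0^tT(t,\tau)\PP f(\tau)\,d\tau,\\
\mathcal N(w,\eta)(t)&=\int_0^tT(t,\tau)\PP\big[\eta^2b\cdot\nabla b+\eta\dv(b\otimes w+w\otimes b)+\dv(w\otimes w)\big]d\tau .
\end{align*}

We first estimate $H$. The force $f$ vanishes outside $[0,1]\cup[T_*,2T_*]$. On $[0,1]$ it is $\chi'U_{s_0}$ plus the divergence of a tensor bounded pointwise by $C|U_{s_0}|$. On $[T_*,2T_*]$ we have $\|f\|_{12/5}\le C(s_0)/T_*$, because $\Sigma_0$ is a smooth curve in $\R\times X$. The $L^{12/5}$-$L^{24}$ exponent in \eqref{d1} is $9/16$. Hence
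\begin{equation}\label{H}
\|H\|_{\mathcal E}\le C\delta+C[U_{s_0}]+C(s_0)T_*^{-1/16},
\end{equation}
where $C$ does not depend on $s_0$ or $T_*$.

Next let $(w,\eta)=\mathcal Jy$. By \eqref{d2}, \eqref{ker} and \eqref{J}, the $L^{24}$ norms of the three terms of $\mathcal N$ are at most $C\|y\|_{\mathcal E}^2$ times
\[
\int_0^t\frac{\gamma(t-\tau)}{1+\tau}\,d\tau,\qquad
\int_{[0,t]\cap[T_*,2T_*]}\frac{(t-\tau)^{-1/2}}{1+\tau}\,d\tau,\qquad
\int_0^t\frac{(t-\tau)^{-9/16}}{1+\tau}\,d\tau,
\]
respectively. Each integral is at most $C\varrho(t)$, uniformly in $T_*$. Since $\mathcal N$ is quadratic, the same estimates give
\[
\|\mathcal N\mathcal Jy-\mathcal N\mathcal J\tilde y\|_{\mathcal E}\le C_1(\|y\|_{\mathcal E}+\|\tilde y\|_{\mathcal E})\|y-\tilde y\|_{\mathcal E},
\]
with $C_1$ independent of $s_0$ and $T_*$.

Choose $\delta$ and $s_0$ small, and then $T_*$ large, so that Proposition \ref{inverse} applies and \eqref{H} is at most $1/(32C_1)$. The map
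\[
y\mapsto(y-\mathcal M\mathcal Jy)+H-\mathcal N\mathcal Jy
\]
sends the ball $\|y\|_{\mathcal E}\le1/(8C_1)$ into itself and has Lipschitz constant at most $3/4$ there. Its fixed point gives a solution $(w,\eta)=\mathcal Jy$ of \eqref{int}.

The function $h=h_0+\eta$ is smooth, vanishes near $0$, and equals $\lambda_1$ for $t\ge2T_*$. We have $|\eta|\le CT_*^{-1/2}$, while $h_0\ge\min_{[s_0,1]}\lambda_s>0$ on the support of $\eta$. So the stated bounds on $h$ hold for large $T_*$.

Now regard $h$ as given. By the classical local theory and Serrin's criterion (see \cite{He2}, \cite{So}), problem \eqref{NS} with initial value $a$ has a unique strong solution $u$ on a maximal interval $[0,t^*)$, with
\[
u-h(b-e)\in C([0,t^*);D_2)\cap C^1([0,t^*);L^2_\sigma).
\]
It is smooth for $t>0$, and $\|u(t)\|_{24}$ is unbounded if $t^*<\infty$. The field $\tilde w=u-\widetilde U-\eta(b-e)$ belongs to $C([0,t^*);E)$ and solves \eqref{int} with the same $\eta$. On each compact subinterval,
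\[
\|(w-\tilde w)(t)\|_{24}\le C\int_0^t(t-\tau)^{-9/16}\|(w-\tilde w)(\tau)\|_{24}\,d\tau ,
\]
so $\tilde w=w$. Hence $t^*=\infty$ and \eqref{decomp} holds for all $t$.

For $t\ge2T_*+1$ we have $u(t)-U_1=w(t)$ and
\[
w(t)=e^{-A_{\lambda_1}}w(t-1)-\int_{t-1}^te^{-(t-\tau)A_{\lambda_1}}\PP\dv\big(U_1\otimes w+w\otimes U_1+w\otimes w\big)\,d\tau .
\]
Using \eqref{d1} and \eqref{d2} with $r=\infty$ and $q=24$ or $12$, we obtain $\|w(t)\|_\infty\le C\varrho(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{starting}]
Take $\mathcal G$ and $N$ from Theorem \ref{generic}, and let $\lambda\notin N$. Follow $\Sigma_0$ from the end at which the speed tends to zero, and let $(\lambda_1,U_1)$ be the first point with $\lambda_1=\lambda$. This point has no neutral mode, and $\lambda_s\le\lambda$ on the arc leading to it. Proposition \ref{steer} with $a=0$ gives the theorem, with $U=U_1$.
\end{proof}

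\begin{proof}[Proof of Corollary \ref{large}]
Keep the body at rest at first. By \cite{MS} and \cite{He2}, there is a Leray-Hopf solution with initial value $u_0$ which is strong for large $t$ and tends to zero in $L^2\cap L^\infty$. At some time $\bar t$ its value therefore satisfies the assumptions on $a$ in Proposition \ref{steer}. We start at $\bar t$ the acceleration given by that proposition, with the same target $(\lambda_1,U_1)$ as above.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, J. Math. Pures Appl. 36 (1957), 235--249.
\bibitem{Ba} K. I. Babenko, On stationary solutions of the problem of flow past a body of a viscous incompressible fluid, Math. USSR-Sb. 20 (1973), 1--25.
\bibitem{BP} S. Bochner and R. S. Phillips, Absolutely convergent Fourier expansions for non-commutative normed rings, Ann. of Math. 43 (1942), 409--418.
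\bibitem{BdM} L. Boutet de Monvel, Boundary problems for pseudo-differential operators, Acta Math. 126 (1971), 11--51.
\bibitem{CKL} Y. Chitour, D. Kateb and R. Long, Generic properties of the spectrum of the Stokes system with Dirichlet boundary condition in $\R^3$, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 119--167.
\bibitem{CT} J.-M. Coron and E. Tr\'elat, Global steady-state controllability of one-dimensional semilinear heat equations, SIAM J. Control Optim. 43 (2004), 549--569.
\bibitem{Fa} H. O. Fattorini, Some remarks on complete controllability, SIAM J. Control 4 (1966), 686--694.
\bibitem{F} R. Finn, Stationary solutions of the Navier-Stokes equations, Proc. Sympos. Appl. Math. 17 (1965), 121--153.
\bibitem{FT} C. Foias and R. Temam, Structure of the set of stationary solutions of the Navier-Stokes equations, Comm. Pure Appl. Math. 30 (1977), 149--164.
\bibitem{Fu} A. V. Fursikov, Stabilizability of two-dimensional Navier-Stokes equations with help of a boundary feedback control, J. Math. Fluid Mech. 3 (2001), 259--301.
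\bibitem{Ga07} G. P. Galdi, Further properties of steady-state solutions to the Navier-Stokes problem past a three-dimensional obstacle, J. Math. Phys. 48 (2007), 065207.
\bibitem{Ga} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier-Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.
\bibitem{GHS} G. P. Galdi, J. G. Heywood and Y. Shibata, On the global existence and convergence to steady state of Navier-Stokes flow past an obstacle that is started from rest, Arch. Rational Mech. Anal. 138 (1997), 307--318.
\bibitem{GH} G. P. Galdi and T. Hishida, The transition problem between time-independent motions of a body in a viscous liquid, arXiv:2503.00571.
\bibitem{Gr} G. Grubb, \emph{Functional Calculus of Pseudodifferential Boundary Problems}, 2nd ed., Birkh\"auser, 1996.
\bibitem{Hen} D. Henry, \emph{Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations}, Cambridge Univ. Press, 2005.
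\bibitem{He1} J. G. Heywood, The exterior nonstationary problem for the Navier-Stokes equations, Acta Math. 129 (1972), 11--34.
\bibitem{He2} J. G. Heywood, The Navier-Stokes equations: on the existence, regularity and decay of solutions, Indiana Univ. Math. J. 29 (1980), 639--681.
\bibitem{Hi} T. Hishida, Decay estimates of gradient of a generalized Oseen evolution operator arising from time-dependent rigid motions in exterior domains, Arch. Rational Mech. Anal. 238 (2020), 215--254; numbering as in arXiv:1908.04080.
\bibitem{HM} T. Hishida and P. Maremonti, Navier-Stokes flow past a rigid body: attainability of steady solutions as limits of unsteady weak solutions, starting and landing cases, J. Math. Fluid Mech. 20 (2018), 771--800.
\bibitem{KS} T. Kobayashi and Y. Shibata, On the Oseen equation in the three dimensional exterior domains, Math. Ann. 310 (1998), 1--45.
\bibitem{L} J. Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, J. Math. Pures Appl. 12 (1933), 1--82.
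\bibitem{MS} T. Miyakawa and H. Sohr, On energy inequality, smoothness and large time behavior in $L^2$ for weak solutions of the Navier-Stokes equations in exterior domains, Math. Z. 199 (1988), 455--478.
\bibitem{P} F. Palma, Navier-Stokes flow past a translating body: attainability of the steady state as limit of an $L^p$ weak solution, arXiv:2610.28150.
\bibitem{ST} J.-C. Saut and R. Temam, Generic properties of nonlinear boundary value problems, Comm. Partial Differential Equations 4 (1979), 293--319.
\bibitem{Sa} L. I. Sazonov, Justification of the linearization method in the flow problem, Russian Acad. Sci. Izv. Math. 45 (1995), 315--337.
\bibitem{ScT} M. Schmidt and E. Tr\'elat, Controllability of Couette flows, Commun. Pure Appl. Anal. 5 (2006), 201--211.
\bibitem{Sh} Y. Shibata, On an exterior initial boundary value problem for Navier-Stokes equations, Quart. Appl. Math. 57 (1999), 117--155.
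\bibitem{So} H. Sohr, \emph{The Navier-Stokes Equations. An Elementary Functional Analytic Approach}, Birkh\"auser, 2001.
\bibitem{T} T. Takahashi, Existence of a stationary Navier-Stokes flow past a rigid body, with application to starting problem in higher dimensions, arXiv:2009.05321.
\end{thebibliography}

\end{document}
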